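\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\V}{\mathsf{V}^0_2}
\newcommand{\TT}{\mathsf{tt}}
\newcommand{\Ckt}{\mathsf{Ckt}}
\newcommand{\Comp}{\mathsf{Comp}}
\newcommand{\LB}{\mathsf{LB}}
\newcommand{\Hard}{\mathsf{Hard}}
\newcommand{\Log}{\mathsf{Log}}
\newcommand{\Th}{\mathsf{Th}_{\Pi_1}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\val}[1]{[\![#1]\!]}

\title{On the Unprovability of Deterministic Circuit Lower Bounds\\ in Constant-Depth Frege and $\mathsf{V}^0_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

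\begin{document}
\maketitle

\begin{abstract}
We show that constant-depth Frege systems have no short proofs of super-polynomial circuit lower bounds. For every $d$ there is $\eps>0$ such that, for large $n$, every Boolean function $f$ on $n$ bits and every $s\ge n^{1/\eps}$, the truth-table formula stating that $f$ has no deterministic circuit of size $s$ requires depth-$d$ proofs of size $2^{s^\eps}$.

As a consequence, the theory $\V$, which contains $\mathsf{S}_2(\alpha)$, does not prove that SAT requires circuits of size $n^{\log^* n}$. Razborov (1995) obtained this for the fragment $\mathsf{S}^2_2(\alpha)$ under a cryptographic assumption. We also show that Shannon's theorem on the existence of hard functions is independent of $\V$. All results are unconditional. They rest on a new switching lemma for formulas that can read every wire of a circuit on every input.
\end{abstract}

\section{Introduction}

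\subsection{Context and motivation}

Several strong complexity lower bounds are known to be unprovable in bounded arithmetic \cite{PS21,LO23}. Chen, Li, and Oliveira \cite{CLO25} identify three steps that separate these results from the unprovability of $\mathsf{NP}\not\subseteq\mathsf{P}/\mathsf{poly}$. One has to pass
\begin{enumerate}[label=(\Alph*)]
\item from average-case to worst-case hardness,
\item from sub-exponential to super-polynomial size, and
\item from co-nondeterministic to deterministic circuits.
\end{enumerate}
They take the first two steps for the intuitionistic theory $\mathsf{IS}^1_2$ and leave the third open.

Step (C) is of a different kind from the others. The results above turn a proof into an algorithm that finds an error of a given circuit, and then rule out the algorithm. When the truth table and the computations of a deterministic circuit are part of the statement, as in \cite[Appendix A]{CLO25}, an error can be found by inspection. The statement is then essentially universal, so witnessing theorems say nothing about it. The known way to show that such a statement is unprovable is to prove a lower bound for its propositional translations, the \emph{truth-table formulas}.

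This program was started by Razborov \cite{Razb95a,Razb95b}. Assuming strong pseudorandom generators, he showed that $\mathsf{S}^2_2(\alpha)$ cannot refute that $\alpha$ encodes a circuit of size $n^{\log^* n}$ for SAT. The full theory $\mathsf{S}_2(\alpha)$ corresponds to constant-depth Frege proofs. Exponential lower bounds for these proofs have been known for thirty years \cite{Ajt94,PBI93,KPW95}, but not for truth-table formulas. Among fragments of Frege, the strongest result is Razborov's lower bound for resolution over $k$-DNFs with logarithmic $k$ \cite{Razb15}. Khaniki, Pich, and Sokolov \cite{KPS26} recently recorded the constant-depth case as open.

\subsection{Results}

We settle this case for every Boolean function. This gives the unprovability of \emph{worst-case}, \emph{super-polynomial} lower bounds against \emph{deterministic} circuits in Razborov's setting, for all levels of $\mathsf{S}_2(\alpha)$ and with no hardness assumption.

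\paragraph{Formalizations.} For $f\colon\zo^n\to\zo$, the formula $\TT(f,s)$ has variables that describe a circuit with $s$ gates, and a variable for the value of each gate on each input. It says that some gate is evaluated incorrectly or some output differs from $f$. It has size $2^n\cdot\mathrm{poly}(n,s)$, and it is a tautology exactly when $f$ has no circuit of size $s$.

In the two-sorted theory $\V$, let $\Comp_s(\alpha,\varphi,n)$ say that the set $\alpha$ encodes a circuit with $n$ inputs and $s(n)$ gates together with its computations, and that the output on each $x\in\zo^n$ is $\varphi(x)$. Here $\varphi$ is either a bounded formula, such as the usual definition of SAT, or a set variable $\gamma$. We consider the sentences
\begin{align*}
\LB(\varphi,s)&:\quad \forall n_0\in\Log~\exists n\in\Log~\text{with}~n\ge n_0~~\forall\alpha~\neg\Comp_s(\alpha,\varphi,n),\\
\Hard(s)&:\quad \forall n_0\in\Log~\exists n\in\Log~\text{with}~n\ge n_0~~\exists\gamma~\forall\alpha~\neg\Comp_s(\alpha,\gamma,n).
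\end{align*}
Both claim hardness only for infinitely many lengths, which makes their unprovability stronger. We call $s$ \emph{admissible} if it is positive, nondecreasing, computable in time $\mathrm{poly}(n)$, and satisfies $n^{\omega(1)}\le s(n)\le 2^{n/2}$ for large $n$.

\begin{thm}\label{thm:frege}
For every Frege system and every $d$ there is $\eps>0$ such that the following holds for all sufficiently large $n$. For every $f\colon\zo^n\to\zo$ and every $s\ge n^{1/\eps}$, the formula $\TT(f,s)$ has no depth-$d$ proof of size at most $2^{s^\eps}$.
\end{thm}

So for each depth there is a fixed $k$ such that no $n^k$ circuit lower bound has proofs of size polynomial in the length of the truth table. Since a proof can try all circuits in size $2^{\mathrm{poly}(s)}$, the bound is optimal up to the value of $\eps$.

\begin{thm}\label{thm:arith}
Let $s$ be admissible. The following results hold:
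\begin{enumerate}[label=(\roman*)]
\item \emph{[Unprovability]} $\V\nvdash\LB(\varphi,s)$ for every bounded formula $\varphi(x)$. In particular, $\V\nvdash\LB(\mathsf{SAT},s)$.
\item \emph{[Independence]} $\V$ neither proves nor refutes $\Hard(s)$.
\end{enumerate}
\end{thm}

Item (ii) is an unconditional independence result about circuit size, a goal raised in \cite{CLO25}. We stress that Theorem \ref{thm:arith} does not carry out Step (C) for $\mathsf{IS}^1_2$ or $\mathsf{PV}_1$ with truth tables as first-order objects. Those theories correspond to Extended Frege (see Section \ref{sec:interp}).

To prove Theorem \ref{thm:frege} we fix the wiring of the circuit and leave only some constant gates undetermined. We call these the \emph{seed}. The usual method would now fix most variables at random and leave a smaller hard instance. The difficulty is that all $2^n$ computations are determined by the same short seed. The seed bits that remain free must influence every output, and in an ordinary circuit they do so through gates that a proof can name in advance. We build circuits in which those gates cannot be predicted.

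\begin{thm}[Informal, see Theorem \ref{thm:switch}]\label{thm:switch-informal}
Every circuit $\cN$ with a seed can be compiled into a polynomially larger circuit $\cN^+$ with the following property. Given exponentially many narrow DNFs that read the wires of $\cN^+$ on all inputs, one can fix part of the seed so that $\cN^+$ collapses to $\cN$, up to additive constants, and each DNF becomes a shallow decision tree, apart from its conditions on the outputs.
\end{thm}

The compiler replaces each wire of $\cN$ by a bundle of wires, of which one will depend on the free seed. The bundle passes through many stages. Each stage moves the entries by a pseudorandom function and adds pseudorandom pads. Random functions make any two paths merge, so the two arguments of a gate meet although the circuit never locates them.

The pseudorandom choices are themselves computed on wires, so a DNF can read all of them. We get around this by coloring the stages periodically. A narrow term misses some color, so the DNF splits into a few parts, each blind to one color. For such a part, the stages of the missing color act as a hidden random restriction, and a standard switching argument applies. We iterate the compiler once for each level of the proof, starting from a Nisan--Wigderson generator.

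\subsection{Related work}

Lower bounds for truth-table formulas are known for polynomial calculus degree \cite{Razb98}, resolution \cite{Raz04}, resolution over $k$-DNFs \cite{Razb15}, polynomial calculus resolution over $\F_2$ \cite{GGRT26}, and, for certain functions, Sum-of-Squares \cite{AR23}. For constant-depth Frege the closest results are reductions from the pigeonhole principle. Kraj\'\i\v{c}ek \cite{Kra09} gave a hard generator that stretches its seed by one bit. Khaniki \cite{Kha22} proved hardness for Nisan--Wigderson generators based on suitably encoded $\mathsf{NP}\cap\mathsf{coNP}$ functions. Neither result applies to $\TT(f,s)$.

The results based on witnessing \cite{PS21,LO23,CLO25,JT26} concern stronger lower bounds in other theories and are incomparable with ours. Pich \cite{Pic15} used witnessing to show that $\mathsf{V}^0$ does not prove an $n^{\log n}$ lower bound for SAT, in a formalization where the theory must produce an input on which the circuit errs. That argument gives no propositional lower bound. In the opposite direction, Atserias, Buss, and M\"uller \cite{ABM23} showed that $\V$ is consistent with $\mathsf{NEXP}\not\subseteq\mathsf{P}/\mathsf{poly}$.

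Our proof uses several known ideas. Assigning decision trees to the formulas of a proof is the method of \cite{Ajt94,PBI93,KPW95}. Depth-dependent gadgets appear in \cite{Kra94}, and random projections to a smaller instance in \cite{PRST16,Has21}. Lemma \ref{lem:blocks} is a variant of H\aa stad's switching lemma \cite{Has86} with Razborov's encoding proof \cite{Razb95a}, and we derandomize it in the manner of Trevisan and Xue \cite{TX13}. The coloring is in the spirit of circuits that resist probing \cite{ISW03}. The use of Nisan--Wigderson designs \cite{NW94} in proof complexity is from \cite{ABRW04}, and the iterated formulas in Theorem \ref{thm:iter} come from Kraj\'\i\v{c}ek's notion of pseudo-surjectivity \cite{Kra04}. The new ingredient is the compiler and its analysis.

\section{Preliminaries}

\subsection{Frege systems and bounded arithmetic}

Formulas are built from variables, $0$, $1$, $\neg$, and binary $\vee$. Other connectives are abbreviations. A Frege system is a sound and implicationally complete finite set of schematic rules. The \emph{disjuncts} of $\phi\vee\chi$ are the disjuncts of $\phi$ and those of $\chi$, and any other formula is its own only disjunct. Variables and constants have depth $0$, and negation preserves depth. The depth of a disjunction is one more than the largest depth of a disjunct. The size of a proof is its number of symbols. Other usual conventions change depth by a constant factor and size by a polynomial.

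\paragraph{Formalization of circuit lower bounds.} A circuit has input nodes $1,\dots,n$ and gates $n+1,\dots,n+s$, each computing a function of two earlier nodes. The last gate is the output. The CNF $\Ckt_{n,s}$ has \emph{wiring variables} $\mathsf{left}_{g,h}$ and $\mathsf{right}_{g,h}$ for each gate $g$ and $h<g$, variables $\mathsf{op}_{g,a,b}$ for $a,b\in\zo$, and variables $u_{x,g}$ for each $x\in\zo^n$ and each node $g$. Its clauses say that:
\begin{itemize}
\item for each gate $g$, exactly one $\mathsf{left}_{g,h}$ and exactly one $\mathsf{right}_{g,h}$ is true;
\item $u_{x,j}=x_j$ for $j\le n$;
\item $\mathsf{left}_{g,h}\wedge\mathsf{right}_{g,h'}\wedge(u_{x,h}=a)\wedge(u_{x,h'}=b)\rightarrow(u_{x,g}\leftrightarrow\mathsf{op}_{g,a,b})$.
\end{itemize}
All clauses have constant width except $\bigvee_h\mathsf{left}_{g,h}$ and $\bigvee_h\mathsf{right}_{g,h}$. Given formulas $\Phi=(\Phi_x)_{x\in\zo^n}$, the \emph{constraints} are these clauses and the formulas $u_{x,n+s}\leftrightarrow\Phi_x$. We let $\TT(\Phi,s)$ be the disjunction of the negations of the constraints. Taking $\Phi_x$ to be the constant $f(x)$ gives $\TT(f,s)$.

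\paragraph{Theories.} We refer to \cite{Kra95,ABM23} for background. The theory $\mathsf{S}_2(\vec\alpha)$ has Buss's basic axioms and induction for all bounded formulas, which may use the uninterpreted predicates $\vec\alpha$. The theory $\V$ has a second sort for bounded sets, with induction and comprehension for bounded formulas that contain no set quantifiers. We write $n\in\Log$ if $n=|N|$ for some number $N$, so that $n$-bit strings are numbers. The formula $\Comp_s(\alpha,\varphi,n)$ is the bounded formula saying that $\alpha$ is an assignment satisfying $\Ckt_{n,s(n)}$ in which $u_{x,n+s(n)}\leftrightarrow\varphi(x)$ for all $x<2^n$.

The translation $\langle\chi\rangle_N$ of a bounded formula $\chi(N)$ treats each $\alpha_i(j)$ as a variable and expands the bounded quantifiers. Let $\Th$ be the set of true sentences $\forall y\,\eta(y)$, where $\eta$ is bounded and uses no sets or uninterpreted predicates.

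\begin{thm}[Paris and Wilkie \cite{PW85}; see {\cite[Section 9.1]{Kra95}}]\label{thm:PW}
If $\chi$ is bounded and $\mathsf{S}_2(\vec\alpha)+\Th\vdash\forall N\,\chi(N)$, then the formulas $\langle\chi\rangle_N$ have Frege proofs of constant depth and size $2^{|N|^{O(1)}}$.
\end{thm}

The theorem is usually stated without $\Th$. By Parikh's theorem, an axiom $\forall y\,\eta(y)$ is needed only for $y$ below a term in $N$. It then translates to a true variable-free formula, which has a short proof.

\subsection{Complexity theory}

A distribution on bit strings is \emph{$K$-wise independent} if any $K$ of its bits are jointly uniform.

\begin{thm}[Braverman \cite{Bra10}]\label{thm:brav}
There is a constant $b$ such that the following holds for $S\ge2$, $0<\delta\le1/2$, and $K\ge(\log(S/\delta))^b$. The acceptance probabilities of a depth-$3$ circuit of size $S$ under the uniform distribution and under any $K$-wise independent distribution differ by at most $\delta$.
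\end{thm}

\paragraph{Networks.} It is convenient to work with circuits in an additive form.

\begin{defi}
A \emph{network} with $n$ inputs is a finite directed acyclic multigraph in which each node has in-degree $0$ (a \emph{source}) or $2$ (a \emph{gate}). Each node $g$ has an alphabet $\Sigma_g=\F_2^{k_g}$. Each edge $e$ from $h$ to $g$ carries a map $\psi_e\colon\zo^n\times\Sigma_h\to\Sigma_g$, which need not be linear. One gate $o$, with alphabet $\F_2$ and no outgoing edges, is the \emph{output}. The network has \emph{size at most $m$} if it has at most $m$ nodes, each alphabet has at most $m$ elements, and each $\psi_e$ has a Boolean circuit of size at most $m$.
\end{defi}

We call each $x\in\zo^n$ a \emph{row}. A \emph{seed} $z$ gives a value $z_j\in\Sigma_j$ to each source $j$. An \emph{offset} $\theta$ is an arbitrary table with an entry $\theta_{x,g}\in\Sigma_g$ for each row $x$ and gate $g$. Given both, we put $v_{x,j}=z_j$ for sources, and
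\[
v_{x,g}=\theta_{x,g}+\psi_{e_1}(x,v_{x,h_1})+\psi_{e_2}(x,v_{x,h_2})
\]
for a gate $g$ with edges $e_1,e_2$ from $h_1,h_2$. The \emph{wires} of the network are the sources and the pairs $(x,g)$ where $g$ is a gate. The wire $(x,g)$ lies in row $x$, and sources lie in no row.

A \emph{literal} says that a given wire has a given value. A \emph{term} of width $w$ is a conjunction of $w$ literals on distinct wires, and a \emph{DNF} is a set of terms. A \emph{decision tree} queries a wire at each inner node and branches on its value.

\begin{defi}
A term is \emph{closed} if it contains a literal on the output wire of each row that it mentions. A closed term \emph{holds up to outputs} at a seed if its literals on sources hold, and in each row where its output literal holds, all its literals hold.
\end{defi}

\section{Unprovability of Lower Bounds in Constant-Depth Frege}

In this section we prove the switching lemma for networks and derive Theorem \ref{thm:frege} from it.

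\subsection{A switching lemma for networks}

We need two auxiliary lemmas. The first says that a short composition of random functions has small fibers.

\begin{lem}\label{lem:fibers}
Let $Z_j$ be the number of preimages of a fixed point of $[B]$ under a composition of $j$ independent uniformly random functions $[B]\to[B]$. Then $\Pr[Z_j>M]\le 2^{1-M/(j+1)}$.
\end{lem}

\begin{proof}
Reveal the functions from the last one applied to the first. Then $Z_0=1$, and given $Z_j$, the variable $Z_{j+1}$ is binomial with parameters $B$ and $Z_j/B$. Hence
\[
\mathbb{E}\Big[\big(1+\tfrac1{j+2}\big)^{Z_{j+1}}\,\Big|\,Z_j\Big]\le e^{Z_j/(j+2)}\le\big(1+\tfrac1{j+1}\big)^{Z_j}.
\]
By induction, $\mathbb{E}[(1+\frac1{j+1})^{Z_j}]\le2$. Now use Markov's inequality and $(1+\frac1{j+1})^{j+1}\ge2$.
\end{proof}

For the second lemma, consider variables called \emph{cells}, grouped into \emph{blocks} of $B$ cells. Each cell ranges over at most $m$ values. A \emph{label} of a block consists of an assignment to its cells and an ordered pair of positions in $[B]$, possibly equal. Labels for all blocks define a restriction $\rho$, which leaves the cells at the chosen positions unset and gives all other cells their assigned values.

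Let $G_1,G_2,\dots$ be finitely many Boolean functions, each given with a list of at most $k$ cells that includes those it depends on. Their \emph{canonical tree} under $\rho$ repeats the following step. Take the first $G_j$ that is satisfiable under $\rho$ and the answers so far, and output ``none'' if there is no such function. Query all unset cells in its list, and output $j$ if $G_j$ is now satisfied. On any total assignment that extends $\rho$, the tree finds a satisfied function if there is one.

\begin{lem}\label{lem:blocks}
Suppose that $B\ge16km^2$ and that the labels are independent and uniform. For $t\ge1$, the canonical tree has depth at least $t$ with probability at most $2^{-t}$.
\end{lem}

\begin{proof}
Let $\xi$ be the total assignment given by the labels and $S$ the set of unset cells. They are independent, and $\Pr[U\subseteq S]\le(2/B)^{|U|}$ for every fixed set $U$ of cells.

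Suppose the depth is at least $t$. Follow the first path of length at least $t$ up to the end of the step in which the $t$-th query is made. Let these steps concern $G_{j_1},\dots,G_{j_r}$, query the disjoint nonempty sets $U_1,\dots,U_r\subseteq S$, and receive the answers $\pi_1,\dots,\pi_r$. Let $\sigma_i$ be the first assignment to $U_i$ that satisfies $G_{j_i}$ under $\rho\pi_1\cdots\pi_{i-1}$. All of this is determined by $\rho$. For $\ell\ge t$, let $E_\ell$ be the event that the depth is at least $t$ and $U=\bigcup_iU_i$ has size $\ell$. Given any $\rho$ in $E_\ell$, the assignment $\xi$ agrees with $\sigma_1\cdots\sigma_r$ with probability at least $m^{-\ell}$.

When it agrees, $U$ can be recovered from $\xi$ and a short advice string. For each cell of $U$, the advice gives its place in the relevant list, its answer, and whether it ends a step. The first function that $\xi$ satisfies is $G_{j_1}$, so the advice reveals $U_1$ and $\pi_1$. After we overwrite $\xi$ by $\pi_1$, the first satisfied function is $G_{j_2}$, and so on. Thus each $\xi$ determines at most $(2km)^\ell$ sets of size $\ell$, one of which must lie in $S$. It follows that
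\[
m^{-\ell}\Pr[E_\ell]\le(2km)^\ell(2/B)^\ell .
\]
So $\Pr[E_\ell]\le4^{-\ell}$, and we sum over $\ell\ge t$.
\end{proof}

\begin{thm}[Formal version of Theorem \ref{thm:switch-informal}]\label{thm:switch}
There is a constant $c_0\geq 1$ such that the following holds for all sufficiently large $m$. For every network $\cN$ of size at most $m$ with $n\le m$ inputs, there is a network $\cN^+$ of size at most $m^{c_0}$ with $n$ inputs that has the following property.

Let $\theta$ be any offset for $\cN^+$, let $1\le w\le m$, and let $\mathcal{F}$ be a family of at most $2^w$ DNFs over $\cN^+$ whose terms are closed and have width at most $w$. Then there are an offset $\theta'$ for $\cN$ and a map $\iota$ from seeds of $\cN$ to seeds of $\cN^+$ such that, when $\cN$ is evaluated on $(\theta',y)$ and $\cN^+$ on $(\theta,\iota(y))$, the following statements hold as $y$ ranges over all seeds:
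\begin{enumerate}[label=(\roman*)]
\item The two networks have the same output in every row. Each source of $\cN^+$ is a function of at most one source of $\cN$. Each wire of $\cN^+$ in row $x$ is a function of at most two wires of $\cN$, each of which is a source or lies in row $x$.
\item Each $F\in\mathcal{F}$ has a decision tree $D_F$ over $\cN$ of depth at most $4(w+1)^2$ that queries only sources and wires in rows mentioned by $F$. Either $D_F(y)$ is ``none'' and no term of $F$ holds at $\iota(y)$, or $D_F(y)$ is a term of $F$ that holds up to outputs at $\iota(y)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M=m^3$, let $B$ be the least power of two with $B\ge32m^9$, and let $L=2mB+m+1$. Let $K=m^{c_1}$, where the absolute constant $c_1$ is fixed in the proof of Claim \ref{clm:shallow}. We identify $[B]$ with $\F_2^{\log B}$.

\medskip\noindent\textbf{Construction.}
Every long sum below is computed by a chain of gates that hold its partial sums. Identify $\zo^n$ with $\F_{2^n}$, and let $A(x)\in\F_2^{nK}$ list the bits of $1,x,\dots,x^{K-1}$. By the Vandermonde determinant, the vectors $A(x)$ for any $K$ or fewer distinct rows are linearly independent. A \emph{generator} over an alphabet $\Sigma$ has its own sources $r_1,\dots,r_{nK}\in\Sigma$, called \emph{keys}, and computes $\sum_jA_j(x)r_j$. For uniform keys, its values in any $K$ rows are independent and uniform.

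Each node $g$ of $\cN$ is represented in $\cN^+$ by a \emph{bundle} $X_g=(X_g[b])_{b\in[B]}$ of nodes with alphabet $\Sigma_g$. For a source, the bundle consists of $B$ new sources. For a gate $g$ with edges $e_1,e_2$ from $h_1,h_2$, we build bundles $X_{g,0},\dots,X_{g,L}$ and put $X_g=X_{g,L}$. The first of them is
\[
X_{g,0}[b]=\psi_{e_1}(x,X_{h_1}[b])+\psi_{e_2}(x,X_{h_2}[b]).
\]
For $1\le i\le L$, \emph{stage} $(g,i)$ consists of the following nodes:
\begin{enumerate}
\item For each $b\in[B]$, two new generators. One computes a pointer $\tau[b]\in[B]$ and the other a pad $p[b]\in\Sigma_g$.
\item For each $b$, the gate $Y[b]=(X_{g,i-1}[b],0)+(0,\tau[b])$, with alphabet $\Sigma_g\times[B]$.
\item For each $a\in[B]$, a chain computing $X_{g,i}[a]=p[a]+\sum_b\mathrm{sel}_a(Y[b])$. Here $\mathrm{sel}_a(v,a')$ is $v$ if $a'=a$, and $0$ otherwise.
\end{enumerate}
A \emph{final chain} computes the output $\sum_bX_o[b]$. The network has size $\mathrm{poly}(m,K)$, so $c_1$ determines $c_0$.

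All wires of stage $(g,i)$, including its keys, have \emph{color} $i\bmod(m+1)$. Wires outside the stages have no color.

\medskip\noindent\textbf{The effect of the offset.}
In the presence of $\theta$, stage $(g,i)$ still acts in row $x$ by
\begin{equation}\label{eq:stage}
X_{g,i}[a]=p_{x,g,i}[a]+\sum_{b\,:\,\tau_{x,g,i}[b]=a}X_{g,i-1}[b].
\end{equation}
Here $\tau_{x,g,i}$ is the vector $\tau$ plus a constant vector, and $p_{x,g,i}$ is $p$ plus a vector that depends only on $\theta$ and $\tau$. In each row the map from $(\tau,p)$ to $\omega_{x,g,i}=(\tau_{x,g,i},p_{x,g,i})$ is therefore a bijection. So for uniform keys, the pairs $\omega_{x,g,i}$ of one stage in any $K$ rows are independent and uniform. Different stages are independent, since they have different keys.

\medskip\noindent\textbf{A random embedding.}
Choose a uniform seed $z^0$ of $\cN^+$. For each source $j$ of $\cN$, choose two independent uniform positions $\pos(j),\pos'(j)\in[B]$. Let $\iota(y)$ be $z^0$ with the entry $X_j[\pos(j)]$ replaced by $y_j$, for every $j$. There is a seed $y^0$ with $\iota(y^0)=z^0$. We mark the values of bundles at $z^0$ by a superscript $0$.

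In each row $x$ we follow the positions that can depend on $y$. For a source put $\pos(x,j)=\pos(j)$. For a gate $g$ as above, two \emph{tokens} start at $a_0=\pos(x,h_1)$ and $a'_0=\pos(x,h_2)$, and move by
\[
a_i=\tau_{x,g,i}[a_{i-1}],\qquad a'_i=\tau_{x,g,i}[a'_{i-1}].
\]
Put $\pos(x,g)=a_L$. A \emph{window} is a sequence of at most $m$ consecutive stages of one gate. Consider two events:
\begin{description}
\item[\textsf{Merge}.] For every row and every gate, $a_i=a'_i$ for all $i\ge2mB$.
\item[\textsf{Narrow}.] For every row and every window, each point has at most $M$ preimages under the composition of the pointer maps of the window.
\end{description}
In a fixed row, all pointer maps are independent and uniform. Distinct tokens meet at each stage with probability $1/B$ and then stay together, so \textsf{Merge} fails with probability at most $2^nme^{-2m}$. By Lemma \ref{lem:fibers}, \textsf{Narrow} fails with probability at most $2^nm^2LB\cdot2^{1-M/(m+1)}$. For large $m$ these two bounds add up to less than $1/4$.

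\begin{clm}\label{clm:embed}
If \textsf{Merge} holds, there is an offset $\theta'$ for which Item (i) holds. Moreover, at every seed $\iota(y)$ and in every row, $X_{g,i}$ agrees with $X^0_{g,i}$ outside the positions $a_i$ and $a'_i$.
\end{clm}

\begin{proof}[Proof of Claim \ref{clm:embed}]
Fix a row $x$. Choose the entries $\theta'_{x,g}$ in topological order so that $v_{x,g}(y^0)=X^0_g[\pos(x,g)]$ for $g\ne o$, and $v_{x,o}(y^0)$ is the output of $\cN^+$ at $z^0$. Write $\delta\mathbf{e}_a$ for the vector with $\delta$ at position $a$ and zeros elsewhere. We show by induction that at $\iota(y)$,
\begin{equation}\label{eq:diff}
X_g=X_g^0+\big(v_{x,g}(y)-v_{x,g}(y^0)\big)\,\mathbf{e}_{\pos(x,g)}.
\end{equation}
This is clear for sources. For a gate $g$ and $k=1,2$, let
\[
\delta_k=\psi_{e_k}(x,v_{x,h_k}(y))-\psi_{e_k}(x,v_{x,h_k}(y^0)).
\]
Since $h_k\neq o$, the induction hypothesis says that $X_{h_k}$ has the entry $v_{x,h_k}(y)$ at position $\pos(x,h_k)$ and agrees with $X^0_{h_k}$ elsewhere. This gives the case $i=0$ of
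\[
X_{g,i}=X^0_{g,i}+\delta_1\mathbf{e}_{a_i}+\delta_2\mathbf{e}_{a'_i},
\]
and \eqref{eq:stage} gives the other cases. At $i=L$ the tokens coincide, and $\delta_1+\delta_2=v_{x,g}(y)-v_{x,g}(y^0)$. This proves \eqref{eq:diff}.

Summing the entries of \eqref{eq:diff} for $g=o$ shows that the outputs agree. The keys do not depend on $y$, so every wire built for $g$ in row $x$ is a function of $v_{x,h_1}(y)$ and $v_{x,h_2}(y)$. For $g=o$ this includes the final chain.
\end{proof}

\noindent\textbf{Hiding a color.}
A term of width at most $w$ misses one of the colors $0,\dots,w$. So we can write each $F\in\mathcal{F}$ as $F_0\cup\dots\cup F_w$, where $F_\lambda$ mentions no wire of color $\lambda$.

Fix $F$ and $\lambda$. Call the stages of color $\lambda$ \emph{hidden} and the others \emph{visible}. Fix the keys of all visible stages, and assume that \textsf{Narrow} holds for the windows made of visible stages. This assumption concerns only the keys just fixed.

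The \emph{blocks} are the bundles $X_j$ for sources $j$ of $\cN$ and, separately in each row, the bundles $X_{g,i}$ for hidden stages $(g,i)$. Their entries are the cells. In each row, the block produced by the last hidden stage of $o$ is \emph{terminal}. Every wire that does not have color $\lambda$ is a function of the cells, and this function does not involve the hidden keys:
\begin{itemize}
\item The keys and generator wires of visible stages are constants.
\item From any other wire of a visible stage $(g,i)$, go back through at most $m$ visible stages to a block or to $X_{g,0}$. A partial sum for $X_{g,i}[a]$ depends only on those entries of $X_{g,i-1}$ that point to $a$. So by \textsf{Narrow}, the wire depends on at most $M$ entries of the bundle reached.
\item An entry of $X_{g,0}$ depends on one entry of $X_{h_1}$ and one of $X_{h_2}$. Each of these depends on at most $M$ cells, because every gate has a hidden stage.
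\item The final chain depends only on the terminal block of its row. By \eqref{eq:stage}, the output is the sum of the cells of that block plus a constant.
\end{itemize}
Thus each such wire has a list of at most $2M^2$ non-terminal cells on which it can depend. These cells are sources or lie in the row of the wire.

Next we give each block a label. The block $X_j$ gets $(X^0_j,\pos(j),\pos'(j))$. The block $X_{g,i}$ in row $x$ gets
\[
\big(X^0_{g,i},\ \tau_{x,g,i}[a_{i-1}],\ \tau_{x,g,i}[b]\big),
\]
where $b=a'_{i-1}$ if $a'_{i-1}\ne a_{i-1}$, and otherwise $b$ is the least position different from $a_{i-1}$. The two positions in the label include $a_i$ and $a'_i$. Let $\rho$ be the restriction defined by the labels of the non-terminal blocks.

For $\sigma\in\F_2$, let $W_{x,\sigma}$ be the unique assignment to the terminal block of row $x$ that produces the output $\sigma$ and agrees with the label of that block outside its first chosen position. For a term $C\in F_\lambda$, define a function $\widetilde C$ of the non-terminal cells as follows. Express each wire of $C$ through the cells. In each row $x$ of $C$, substitute $W_{x,\sigma}$ for the terminal block, where $\sigma$ is the output that $C$ prescribes for that row. Then $\widetilde C$ has a list of at most $2wM^2\le 2m^7$ cells. Let $D_{F,\lambda}$ be the canonical tree of the functions $\widetilde C$, in a fixed order, under $\rho$.

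\begin{clm}\label{clm:shallow}
Let $t=2w+3$. For visible keys fixed as above, $D_{F,\lambda}$ has depth at least $t$ with probability at most $2^{1-t}$.
\end{clm}

\begin{proof}[Proof of Claim \ref{clm:shallow}]
Let $\omega_x$ list the pairs $\omega_{x,g,i}$ of all hidden stages in row $x$. This is a string of $Q=m^{O(1)}$ bits, where $Q$ does not depend on $K$. By \eqref{eq:stage}, the labels in row $x$ are determined by $\omega_x$ and the labels of the source blocks. So the tree is a function of $\omega=(\omega_x)_x$ and the source labels, and this function makes sense for every string $\omega$.

Suppose first that $\omega$ is uniform. Reveal the source labels, and then the pairs $\omega_{x,g,i}$ row by row in topological order. When $\omega_{x,g,i}$ is revealed, $a_{i-1}$, $b$, and $X^0_{g,i-1}$ are already determined. The two positions of the new label are values of a fresh random function at distinct points. The fresh pad makes $X^0_{g,i}$ uniform and independent of that function. Hence all labels are independent and uniform. Conditioning on the terminal labels fixes the functions $\widetilde C$. Lemma \ref{lem:blocks} with $k=2m^7$ now bounds the probability by $2^{-t}$.

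In the actual experiment, $\omega$ is $K$-wise independent and is independent of the source labels. Fix those labels, and assume for now that $F$ has at most $2^{2m^2}$ terms. We write the event that the depth is at least $t$ as a depth-$3$ circuit in $\omega$. It is an OR over all transcripts of at most $t$ steps that contain at least $t$ queries. A transcript names, for each step, the term considered, the cells queried, and the answers. There are at most $t\,(2^{2m^2}(m+1)^k)^t$ transcripts. A transcript occurs in the tree exactly when, for each of its steps and under the answers to the earlier steps:
\begin{itemize}
\item each function before the named one is unsatisfiable, and
\item the named function is satisfiable, its unset cells are the named cells, and the answers falsify it unless the step is the last one.
\end{itemize}
This is an AND of conditions that each concern a single term. Such a condition depends on $\omega_x$ for at most $w$ rows, so it is a CNF with at most $2^{wQ}$ clauses. The whole circuit has size $2^{m^{O(1)}}$, with an exponent that does not depend on $c_1$. By Theorem \ref{thm:brav} with $\delta=2^{-t}$, a large enough absolute constant $c_1$ makes the probability at most $2^{-t}+2^{-t}$.

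This fixes $c_1$ and $c_0$. There are at most $(2^n+1)m^{2c_0}<2^{2m}$ literals when $m$ is large, so $F$ does have at most $2^{2m^2}$ terms.
\end{proof}

\noindent\textbf{Conclusion.}
There are at most $2^w(w+1)\le2^{2w}$ pairs $(F,\lambda)$. By Claim \ref{clm:shallow}, the probability that \textsf{Narrow} holds and some $D_{F,\lambda}$ has depth at least $2w+3$ is at most $1/4$. So we can fix an outcome in which \textsf{Merge} and \textsf{Narrow} hold and all these trees have depth at most $2w+2$. Claim \ref{clm:embed} gives $\theta'$ and Item (i).

The tree $D_F$ runs $D_{F,0},\dots,D_{F,w}$ and outputs the first term found, or ``none''. It obtains the value of a cell at $\iota(y)$ by at most two queries to $\cN$, using Item (i). Its depth is at most $2(w+1)(2w+2)=4(w+1)^2$, and it visits only rows mentioned by $F$.

To check correctness, fix $y$ and $\lambda$. By Claim \ref{clm:embed}, the non-terminal cells at $\iota(y)$ extend $\rho$. The last hidden stage of $o$ has index at least $L-m>2mB$, so the two tokens coincide there. The terminal block of row $x$ therefore equals $W_{x,\sigma}$, where $\sigma$ is the actual output of that row. It follows that the substitution defining $\widetilde C$ is correct in each row where the output literal of $C$ holds. So if $C$ holds at $\iota(y)$, then $\widetilde C$ is satisfied. Conversely, if $\widetilde C$ is satisfied, then $C$ holds up to outputs. This proves Item (ii).
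\end{proof}

\subsection{Proof size lower bounds via the switching lemma}

For Theorem \ref{thm:arith} we need to let a proof try a constant number of functions, each defined from the circuits and computations for the earlier ones. Theorem \ref{thm:frege} is the case $c=1$ of the next result.

\begin{thm}[Generalization of Theorem \ref{thm:frege}]\label{thm:iter}
For every Frege system and all $c,d\ge1$ there is $\eps>0$ such that the following holds for all sufficiently large $n$ and all $s\ge n^{1/\eps}$. Let $1\le n_1,\dots,n_c\le n$, and take copies of $\Ckt_{n_1,s},\dots,\Ckt_{n_c,s}$ on disjoint variables. For each $i$, let $\Phi_i=(\Phi_{i,x})_{x\in\zo^{n_i}}$ consist of formulas in the variables of copies $1,\dots,i-1$. Then
\[
\Psi=\TT(\Phi_1,s)\vee\dots\vee\TT(\Phi_c,s),
\]
where the $i$-th formula is written in copy $i$, has no depth-$d$ proof of size at most $2^{s^\eps}$.
\end{thm}

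\begin{proof}
Let $n'=n+c$ and $t_0\ge n'$, and suppose that $\Psi$ has a depth-$d$ proof of size at most $2^{t_0}$. We derive a contradiction provided that $s\ge t_0^a$, where $a$ depends only on $c$, $d$, and the Frege system. The theorem then follows with $\eps=1/(2a)$ and $t_0=\lfloor s^{1/a}\rfloor$. Let $\Gamma$ be the set of subformulas of the proof.

\medskip\noindent\textbf{Parameters and networks.}
Let $R=cd$, and define
\[
w_r=2t_r(t_r+1)^c,\qquad t_{r+1}=5(w_r+1)^2 .
\]
Let the constant $\kappa$ bound the number of subformulas in a rule of the system, and also in a constraint other than $\bigvee_h\mathsf{left}_{g,h}$ and $\bigvee_h\mathsf{right}_{g,h}$, where we count $\Phi_{i,x}$ as an atom. Let $q$ be the least prime greater than $\kappa w_Rn'$.

All our networks have $n'$ inputs. For a row $x$, let $J_x\subseteq\F_q^2$ be the graph of the polynomial over $\F_q$ whose coefficients are the bits of $x$. Then $|J_x|=q$, and $|J_x\cap J_{x'}|<n'$ for $x\ne x'$. The network $\cN_R$ has a one-bit source $z_j$ for each $j\in\F_q^2$, and one chain that computes $\sum_j[j\in J_x]\,z_j$. It has size at most $m_R$, for some $m_R$ with $q\le m_R\le q^{O(1)}$. For $r=R-1,\dots,0$, apply Theorem \ref{thm:switch} with $m=m_{r+1}$ to get $\cN_r=\cN_{r+1}^+$, of size at most $m_r=m_{r+1}^{c_0}$. Since $R$ is a constant, $m_0\le t_0^{O(1)}$.

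For $i\in[c]$ and $x\in\zo^{n_i}$, let $\langle i,x\rangle$ be the row consisting of $i$ written with $c$ bits, followed by $x$ and by zeros. We say that this row has \emph{phase} $i$. No other rows will be used. The phase of a formula is the largest $i$ such that it contains a variable of copy $i$, or $0$ if it has no variables.

\medskip\noindent\textbf{Trees for the variables.}
Give $\cN_0$ the zero offset. For each $i$ and each seed $z$, the output of $\cN_0$ in row $\langle i,x\rangle$ is computed from $x$ by a Boolean circuit of size $O(m_0^2)$. Its wiring does not depend on $z$, and the bits of $z$ enter as constant gates. We choose $a$ so that this size is at most $t_0^a\le s$, and add unused constant gates to reach exactly $s$.

These circuits and their computations define, for each $z$, an assignment that satisfies all $c$ copies of $\Ckt$. In this assignment each variable $p$ is a fixed function of at most two wires. So it is computed by a decision tree $T_p$ of depth at most $2$, which queries only sources and wires in rows of the same phase as $p$. For wiring variables we take single leaves. For the output variable $u_{x,n_i+s}$ of copy $i$, we take the tree that queries the output wire of row $\langle i,x\rangle$.

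\medskip\noindent\textbf{Good rows.}
We will assign to each $\phi\in\Gamma$ a tree $T_\phi$ with leaves labeled $0$ or $1$. It will query only sources and wires in rows whose phase is at most that of $\phi$. The \emph{target} of row $\langle i,x\rangle$ is the tree $T_{\Phi_{i,x}}$, which visits only rows of smaller phase. When $c=1$, all targets are constants.

By induction on the phase, call a row \emph{good} at a seed $z$ if its target visits only good rows at $z$, and the value of the target equals the output of the row. Define
\[
\val{\phi}(z)=\begin{cases}T_\phi(z)&\text{if $T_\phi$ visits only good rows at $z$,}\\ \text{undefined}&\text{otherwise.}\end{cases}
\]
We maintain the following invariants, for all seeds $z$ of the current network.
\begin{enumerate}[label=(I\arabic*)]
\item The tree of a constant is a leaf with that label, and $T_{\neg\phi}$ is $T_\phi$ with its labels flipped.
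\item If $\phi$ is a disjunction and $\val\phi(z)$ is defined, then $\val\phi(z)=1$ if and only if $\val\chi(z)=1$ for some disjunct $\chi$ of $\phi$.
\item The values $T_p(z)$ satisfy all copies of $\Ckt$. The trees of wiring variables are leaves.
\item The tree of $u_{x,n_i+s}$ in copy $i$ visits row $\langle i,x\rangle$ and returns the output of that row.
\end{enumerate}
At the start, the variables have the trees above, and each variable-free formula gets a leaf labeled with its truth value. Negations always get their trees by (I1).

The \emph{full run} of a tree is its run in which each query to a wire in a row is preceded by the full run of the target of that row. If all trees have depth at most $t$, a query in phase $i$ costs at most $(t+1)^i$ queries in total. So a full run makes at most $t(t+1)^c$ queries. If $\val\phi(z)$ is defined, then every row in the full run of $T_\phi$ at $z$ is good.

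\medskip\noindent\textbf{The rounds.}
There is one round for each pair $(i,e)\in[c]\times[d]$, in lexicographic order, and we number the rounds $r=0,\dots,R-1$. Round $r$ starts with an offset for $\cN_r$ and trees of depth at most $t_r$. It assigns trees to the disjunctions $\phi\in\Gamma$ of phase $i$ and depth $e$. Their disjuncts already have trees, and all rows of phase at most $i$ already have targets.

For such a $\phi$ we form a DNF $F_\phi$. For each disjunct $\chi$ and each seed $z^*$ with $\val\chi(z^*)=1$, it has a term that records the values at $z^*$ of all wires in the full run of $T_\chi$, and of the output wires of all rows in that run. These terms are closed and have width at most $w_r$. There are at most $2^{t_0}\le2^{w_r}$ such DNFs, and $w_r\le m_{r+1}$. So Theorem \ref{thm:switch} gives an offset for $\cN_{r+1}$, a map $\iota$, and trees $D_{F_\phi}$.

We first move the existing trees to $\cN_{r+1}$. Replace each query by queries to the at most two wires given by Item (i). If the old query was in a row, also query the output wire of that row. The new tree has depth at most $3t_r$. At $y$ it visits the same rows and returns the same value as the old tree at $\iota(y)$. Since the outputs of the networks agree, induction on the phase shows that the same rows are good at $y$ and at $\iota(y)$. So the new $\val\chi(y)$ equals the old $\val\chi(\iota(y))$, and the invariants are preserved.

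Now let $T_\phi$ run $D_{F_\phi}$. If the result is ``none'', it returns $0$. If the result is a term $C$, it queries the output wires of all rows of $C$ and returns $1$. Its depth is at most $4(w_r+1)^2+w_r\le t_{r+1}$, and it visits only rows of phase at most $i$.

We check (I2) for $\phi$ at a seed $y$, writing $z=\iota(y)$. If $\val\phi(y)=0$, then no term of $F_\phi$ holds at $z$, so no disjunct has value $1$ there. Suppose that $\val\phi(y)=1$, and let the term $C$ that was found come from $\chi$ and $z^*$. All rows of $C$ are good at both $z$ and $z^*$, and $C$ holds up to outputs at $z$. In particular its source literals hold. We show by induction on the phase that its literals in each row hold at $z$. The term $C$ records the path of the target of the row, and this path uses only sources and rows of smaller phase. So the target has the same value at $z$ and $z^*$. As the row is good at both seeds, its output literal holds at $z$, and hence so do its other literals. Therefore $T_\chi$ follows the same path at $z$ as at $z^*$, through good rows, and $\val\chi(z)=1$.

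\medskip\noindent\textbf{The last network.}
After $R$ rounds, every formula in $\Gamma$ has a tree of depth at most $t_R$ over $\cN_R$, with some offset. Whatever the offset is, the wires in row $x$ depend only on the sources in $J_x$, and the output is their sum plus a constant.

\begin{clm}\label{clm:dense}
For any seed $z$ and any $\phi_1,\dots,\phi_\kappa\in\Gamma$, there is a seed $z'$ at which all $\val{\phi_j}$ are defined, and such that $\val{\phi_1}(z')=\val{\phi_1}(z)$ if the latter is defined.
\end{clm}

\begin{proof}[Proof of Claim \ref{clm:dense}]
We fix sources gradually. For each row $x$ visited so far, all of $J_x$ will be fixed, and $x$ will be good under every completion. If $\val{\phi_1}(z)$ is defined, we begin by copying from $z$ the sources queried in the full run of $T_{\phi_1}$, and the sets $J_x$ for the rows of that run.

Then we carry out the remaining full runs. When an unfixed source is queried, we fix it arbitrarily. When a wire in a new row $x$ is queried, the full run of its target has just finished. We fix the rest of $J_x$ so that the output equals the value of the target. This is possible if $J_x$ still has an unfixed source. There are at most $\kappa w_R$ queries in all, and each earlier one fixed at most $n'$ sources of $J_x$. Since $q>\kappa w_Rn'$, such a source exists. Any completion $z'$ has the required properties.
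\end{proof}

By (I1) and (I2), the values $\val{\cdot}(z)$ obey the truth tables of $\neg$ and binary $\vee$ whenever the formulas involved are all defined at $z$. Call $\phi$ \emph{safe} if there is no seed $z$ with $\val\phi(z)=0$.

Every line of the proof is safe. Otherwise take the first line that has value $0$ at some seed, and consider the rule that derives it. By Claim \ref{clm:dense}, we may assume that the instances of all subformulas of the rule are defined at this seed. The rule is sound, so one of its premises has value $0$, a contradiction.

Every constraint is safe as well. Each of the clauses $\bigvee_h\mathsf{left}_{g,h}$ and $\bigvee_h\mathsf{right}_{g,h}$ has a disjunct with value $1$ at all seeds, by (I3). If another constraint has value $0$ at some seed, we may again assume that its at most $\kappa$ subformulas are defined there. For a clause this contradicts (I3). For $u_{x,n_i+s}\leftrightarrow\Phi_{i,x}$, (I4) shows that row $\langle i,x\rangle$ is good, so the two sides have the same value, which is again a contradiction.

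Finally, Claim \ref{clm:dense} gives a seed at which $\val\Psi$ is defined. As $\Psi$ is a line of the proof, its value is $1$. By (I2), the negation of some constraint has value $1$ at this seed. That constraint is not safe, which completes the proof.
\end{proof}

\section{Unprovability of Lower Bounds in \texorpdfstring{$\V$}{V02}}

In this section we use Theorem \ref{thm:iter} to build a model of $\V$ in which every Boolean function has small circuits at all large lengths.

\begin{thm}\label{thm:model}
For every admissible $s$, the theory $\V+\Th+\neg\Hard(s)$ is consistent.
\end{thm}

\begin{proof}
Take predicates $\alpha_1,\alpha_2,\dots$. List all pairs consisting of a bounded formula with two free variables and a positive integer as $(\varphi_i(x,a),k_i)_{i\ge1}$. Allowing repetitions, we can arrange that $\varphi_i$ uses only $\alpha_1,\dots,\alpha_{i-1}$. Write $n_0=|N|$. Let $A_i(N)$ be the bounded formula saying that $\alpha_i$ encodes a circuit with $2n_0^{k_i}$ inputs and $\lfloor s(n_0)/2\rfloor$ gates together with its computations, and that the output is $\varphi_i(x,a)$ on each pair $x,a$ of $n_0^{k_i}$-bit strings. Treating $N$ as a new constant, let
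\[
\mathcal{T}=\mathsf{S}_2(\alpha_1,\alpha_2,\dots)+\Th+\{|N|\ge\ell:\ell\in\mathbb{N}\}+\{A_i(N):i\ge1\}.
\]

We claim that $\mathcal{T}$ is consistent. If not, there are $c$ and $\ell$ such that $\mathsf{S}_2(\vec\alpha)+\Th$ proves
\[
\forall N\,\big(|N|\ge\ell\rightarrow\neg A_1(N)\vee\dots\vee\neg A_c(N)\big).
\]
Apply Theorem \ref{thm:PW}. After routine simplification, the translation of $\neg A_i$ is $\TT(\Phi_i,\lfloor s(n_0)/2\rfloor)$, where $\Phi_i$ consists of the translations of $\varphi_i$. So for all large $n_0$, a formula $\Psi$ as in Theorem \ref{thm:iter} has a proof of constant depth and size $2^{n_0^{O(1)}}$. Its input lengths are $n_0^{O(1)}$ and its circuit size is $n_0^{\omega(1)}$. This contradicts Theorem \ref{thm:iter}.

Take a model of $\mathcal{T}$, and let $I$ be the set of its elements of length at most $n_0^k$ for some standard $k$. This initial segment is closed under the function symbols, so bounded formulas keep their truth values in it, and it satisfies $\mathcal{T}$. Let $\mathcal{X}$ consist of the sets $\{x<b:\varphi(x,a)\}$, where $a,b\in I$ and $\varphi$ is a bounded formula in the predicates $\alpha_i$. Then $(I,\mathcal{X})\models\V+\Th$.

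Let $n\ge n_0$ be a length in this model and let $\gamma\in\mathcal{X}$. Choose $i$ and $a\in I$ such that $x\in\gamma\leftrightarrow\varphi_i(x,a)$ for all $x$, and $n,|a|\le n_0^{k_i}$. In the circuit encoded by $\alpha_i$, replace the inputs for $a$ and for the unused high bits of $x$ by constant gates. The result has at most
\[
\lfloor s(n_0)/2\rfloor+2n_0^{k_i}\le s(n_0)\le s(n)
\]
gates, where the inequalities follow from $\Th$ because $n_0$ is nonstandard. Add unused constant gates to reach exactly $s(n)$. The description and the computations of this circuit are defined from $\alpha_i$ by a bounded formula, so they form a set $\alpha\in\mathcal{X}$ with $\Comp_s(\alpha,\gamma,n)$. Thus $n_0$ witnesses $\neg\Hard(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
By Theorem \ref{thm:model}, $\V\nvdash\Hard(s)$. By comprehension, $\V$ proves $\LB(\varphi,s)\rightarrow\Hard(s)$, which gives Item (i). For large $n$ there are at most $(16(n+s(n))^2)^{s(n)}<2^{2^n}$ circuits with $s(n)$ gates. So $\Hard(s)$ is true, and the sound theory $\V$ does not refute it. This gives Item (ii).
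\end{proof}

\section{Interpretation and Generalization of the Results}\label{sec:interp}

\paragraph{Interpretation.} The theory $\V$ has induction for every predicate in the polynomial hierarchy relative to the circuit and its computations. By Theorem \ref{thm:model}, this does not suffice to prove any admissible lower bound for any function, even with all true $\Pi_1$ sentences about numbers as axioms. A proof must use more, for example exact counting over the set of inputs or the construction of sets by recursion. In the language of proof complexity generators \cite{ABRW04,Kra04}, Theorem \ref{thm:frege} says that the truth-table generator is exponentially hard for depth-$d$ Frege, while stretching $\mathrm{poly}(s)$ bits to $2^{s^{\Omega(1)}}$ bits.

\paragraph{Robustness.} The proof fixes the wiring of the circuit, so the lower bound holds even for the special case of one wiring in which only some constant gates are unknown. It therefore does not matter how the wiring is encoded. The bound also holds for partial functions, because removing output constraints only removes disjuncts from $\TT(f,s)$.

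\paragraph{Limitations.} We do not obtain fixed-polynomial bounds for $\V$. Circuits of size $n^k$ are numbers in that theory, and in Theorem \ref{thm:frege} the exponent $1/\eps$ grows with the depth. We also do not reach $\mathsf{PV}_1$, $\mathsf{S}^1_2$, or $\mathsf{IS}^1_2$ in the formalization of \cite[Appendix A]{CLO25}. A lower bound for $\TT(f,s)$ in Extended Frege would suffice for these. It would follow from a version of Theorem \ref{thm:iter} with no bound on $c$, since the output constraints of new copies can serve as extension axioms. Our argument loses a polynomial in each round and does not extend that far.

\end{document}
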